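# Non-computable Julia sets from polynomial-time parameters, in one and two complex dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct dissipative complex Hénon maps whose Julia sets $J^+$, $J$ and $J^*$ are all non-computable, although the coefficients of the map are computable in polynomial time. Such parameters are dense in the bifurcation locus. The proof also applies to polynomials in one variable, where it makes unconditional a theorem that Braverman and Yampolsky proved under a conjecture. It also gives Hénon maps whose Siegel disks have $C^\infty$ boundary.

## 1. Introduction

A complex number is *poly-time* if it can be approximated within $2^{-m}$ in time polynomial in $m$. A real number is *right-computable* if it is the limit of a computable non-increasing sequence of rationals.

A *picture* of a closed set $X\subset\mathbb C^n$ is a function $\pi(z,m)\in\{0,1\}$, defined for rational points $z$ and $m\in\mathbb N$, which equals $1$ if $\operatorname{dist}(z,X)\le 2^{-m}$ and $0$ if $\operatorname{dist}(z,X)\ge 2\cdot2^{-m}$. The set $X$ is *computable* if it has a computable picture. We call $X$ *halting-hard* if every picture of $X$, used as an oracle, decides the halting problem.

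We study the maps
$$f(x,y)=(p(x)-by,\;x),\qquad p \text{ monic},\quad \deg p\ge2,\quad |b|<1. \tag{1}$$
Let $\mathcal K^+$ be the set of points with bounded forward orbit, and let $J^+=\partial\mathcal K^+$. If $b=0$, then $J^+=J(p)\times\mathbb C$, where $J(p)$ is the usual Julia set. If $b\neq0$, then $f$ is a Hénon map. One then defines $\mathcal K^-$ and $J^-$ using $f^{-1}$, puts $J=J^+\cap J^-$, and lets $J^*\subset J$ be the closure of the saddle periodic points.

### Previous results

Let $r(\theta)$ be the conformal radius of the Siegel disk of $e^{2\pi i\theta}z+z^2$, or $0$ if there is none.

* Braverman and Yampolsky found non-computable quadratic Julia sets [BY06], and then examples with computable parameters [BY07]. They characterized the radii $r(\theta)$ with computable $\theta$ by right-computability.
* They showed that $\theta$ can be taken poly-time **assuming a conjecture** [BY07]. The conjecture says that the Buff–Chéritat function $\Phi+\log r$ of [BC], where $\Phi$ is the Brjuno function, has a computable modulus of continuity. It is a weak form of the Marmi–Moussa–Yoccoz conjecture. Cheraghi and Chéritat [CC] proved the latter on the nowhere dense set of rotation numbers of high type. The argument of [BY07] can plausibly be adapted to that set, but this would not give the theorems below.
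* For Julia sets in $\mathbb C^2$ there are positive results under hyperbolicity assumptions, such as [BW]. I know of no earlier Hénon map whose Julia set is non-computable given its parameters.
* For small $|b|$, the golden-mean Siegel disk of a quadratic Hénon map is bounded by a Jordan curve [GRY]. Yampolsky and Yang [YY] asked whether the boundary can be smooth, and proved that in this golden-mean case it is not $C^1$. In one variable, smooth Siegel disks of polynomials are due to Avila, Buff and Chéritat [ABC04, ABC19].

### New results

**Theorem A (Hénon maps).** *For every poly-time $b$ with $0<|b|<1$ there is a poly-time $c$ such that the sets $J^+$, $J$ and $J^*$ of $(x,y)\mapsto(x^2+c-by,x)$ are all halting-hard.*

Since $b$ and $c$ are computable, an oracle for the parameters does not help in drawing these sets.

**Theorem B (quadratic polynomials, unconditionally).** *A number in $(0,\sup_\theta r(\theta))$ equals $r(\theta)$ for some poly-time $\theta$ if and only if it is right-computable. The poly-time parameters $c$ for which $J(z^2+c)$ is halting-hard are dense in the boundary of the Mandelbrot set.*

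For the general statement, let $p_t(x)$ be a polynomial in $(t,x)$, monic of degree at least $2$ in $x$. Let $f_t$ be given by (1), with $b$ fixed. Call $t_0$ *neutral* if $f_{t_0}$ has a periodic point with a multiplier $\lambda\ne1$ of modulus $1$ whose holomorphic continuation $\lambda(t)$ is not constant. The *bifurcation locus* is the closure of the set of neutral parameters (compare [Mc, Ch. 4] and [DL]).

**Theorem C (density).** *Suppose that $|b|<1$ and that $b$ and the coefficients of $p_t$ are poly-time. Then a dense subset of the bifurcation locus consists of poly-time parameters $t$ with the following properties.*

1. *If $b=0$, then $J(p_t)$ is halting-hard. If $b\neq0$, then $J^+$, $J$ and $J^*$ are halting-hard.*
2. *There is a periodic Siegel disk bounded by a $C^\infty$ Jordan curve.*

**Theorem D (smooth Siegel disks).** *For every complex $b$ with $0<|b|<1$, some quadratic Hénon map of Jacobian $b$ has a Siegel disk bounded by a $C^\infty$ Jordan curve.*

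We bypass the conjecture of [BY07] and do not prove it. The case $|b|=1$ is not treated.

### Method

Our method resembles the mechanism of Rojas and Yampolsky [RY]. Near a parabolic parameter, one can change an invariant set by a definite amount while altering only digits that a time-bounded machine has not reached. They use this against machines that *read* the parameter. We use a similar effect to build a fast machine that *prints* the parameter.

We move towards a parabolic parameter until the Siegel disk has shrunk by a prescribed amount. The difficulty is to know when to stop. The main new step is a test that decides this, at distance $2^{-i}$ from the parabolic parameter, in time polynomial in $i$. It uses no conformal mapping theory and no formula for the radius, so it works in $\mathbb C^2$.

Several ingredients are borrowed. Padding continued fractions with 1's and encoding the halting problem in a radius come from [BY07]. Obtaining smoothness from a decreasing sequence of radii comes from [ABC04]. The Newton scheme follows the a posteriori approach to KAM theory of Moser, Zehnder and de la Llave et al. [LGJV].

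## 2. Admissible families

On vectors and matrices, $|\cdot|$ is the sum of the moduli of the entries. We write $e_1=(1,0)$ and $\mathbb D_s=\{|w|<s\}$.

Fix a compact interval $I$ with rational endpoints and $B\in\mathbb C$ with $|B|<1$. Put $\lambda=e^{2\pi i\theta}$ and $\mu=B/\lambda$. A family $(F_\theta)_{\theta\in I}$ of polynomial maps of $\mathbb C^2$ of degree at most $d$ is *admissible* if:

* **(F1)** $F_\theta(0)=0$, $DF_\theta(0)=\operatorname{diag}(\lambda,\mu)$, and $\det DF_\theta\equiv B$.
* **(F2)** The coefficients are Lipschitz functions of $\theta$.
* **(F3)** There is an integer $R\geq1$ such that, for all $\theta$, every bounded set $S$ with $F_\theta(S)=S$ lies in $\{|z|\le R\}$.

The family is *effective* if its coefficients at a dyadic $\theta$ can be computed within $2^{-m}$ in time polynomial in $m$ and the length of $\theta$. All algorithmic claims below concern effective families. The algorithms are given $d$, $R$, and rational upper bounds for the coefficients, their Lipschitz constants and $1/(1-|B|)$.

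For irrational $\theta$ there is a unique formal series $h_\theta(w)=\sum_{k\ge1}h_k(\theta)w^k$ with $h_1=e_1$ and
$$F_\theta(h_\theta(w))=h_\theta(\lambda w).$$
Indeed, if $F_\theta^{\ge2}$ is the nonlinear part of $F_\theta$, the equation says
$$\operatorname{diag}(\lambda^k-\lambda,\ \lambda^k-\mu)\,h_k=[w^k]\,F_\theta^{\ge2}\Big(\sum_{j<k}h_jw^j\Big)\qquad(k\ge2). \tag{2}$$
From now on, $r(\theta)$ denotes the radius of convergence of $h_\theta$.

**Lemma 1.**
*(a) $r(\theta)=\inf_k (R/|h_k(\theta)|)^{1/k}$.*
*(b) If irrationals $\theta_j\in I$ tend to a rational number, then $r(\theta_j)\to0$.*

*Proof.* (a) For $s<r(\theta)$, the set $h_\theta(\mathbb D_s)$ is bounded and invariant. By (F3) and Cauchy's estimate, $|h_k|s^k\le R$. So $r(\theta)$ is at most the infimum. The infimum is at most the lower limit of the same sequence, which is $r(\theta)$.

(b) Suppose that $\theta_j\to p/q$ and $r(\theta_j)\ge s>0$. By Montel's theorem, a subsequence of $h_{\theta_j}$ converges on $\mathbb D_s$ to a map $h$ with $h'(0)=e_1$ and $F_{p/q}^q\circ h=h$. Thus $F_{p/q}^q$ has infinitely many fixed points. But its fixed points form an affine algebraic set, which is bounded by (F3) and hence finite. ∎

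An irrational $\theta=[a_0;a_1,a_2,\dots]$ has *type $M$* if $a_i\le M$ for all $i\ge1$. In that case $\operatorname{dist}(k\theta,\mathbb Z)\ge 1/((M+2)k)$, so
$$|\lambda^k-1|\ge \frac1{Mk}\qquad(k\ge1). \tag{3}$$
The number is *noble* if $a_i=1$ for all large $i$. Algorithms receive a noble number as a finite list of partial quotients in binary, understood to be followed by 1's. For the convergents $p_n/q_n$ we use the standard estimates
$$q_n^2\ge2^{n-1},\qquad |\theta-p_n/q_n|\le \frac1{a_{n+1}q_n^2}. \tag{4}$$

**Lemma 2.** *For noble $\theta\in I$, the vectors $h_1(\theta),\dots,h_N(\theta)$ can be computed within $2^{-m}$ in time polynomial in $N$, $m$ and the bit-length of $\theta$.*

*Proof.* Let $M$ be the largest of the partial quotients $a_i$, $i\geq 1$. By (2) and (3), the numbers $|h_k|$ with $k\le N$ are majorized by the coefficients of the solution of
$$Y=w+Z\,(Y^2+\dots+Y^d),$$
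where $1\le Z=O(MN)$. The $k$-th coefficient of $Y$ is at most $Z^{k-1}$ times its value for $Z=1$. That value grows at most exponentially in $k$, by the implicit function theorem. So all quantities in (2) have modulus at most $2^{\mathrm{poly}}$, where "poly" is polynomial in $N$ and $\log M$.

Formula (2) expresses $h_k$ as a polynomial of bounded degree, with $O(N^d)$ terms, in the earlier $h_j$, the coefficients of $F_\theta$ and the inverses of the two divisors. Each step therefore multiplies rounding errors by at most $2^{\mathrm{poly}}$. There are $N$ steps, so $m+\mathrm{poly}$ binary places suffice. ∎

## 3. A fast test for the radius

For a power series $g=\sum g_kw^k$ with scalar, vector or matrix coefficients, put
$$\|g\|_s=\sum|g_k|s^k,\qquad Tg(w)=g(\lambda w).$$
The norm is submultiplicative, dominates the supremum on $\overline{\mathbb D}_s$, and is preserved by $T$. Also $\|g'\|_{s-\sigma}\le\|g\|_s/\sigma$. The notation $Tg'$ means $T(g')$.

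**Proposition 3.** *Given a noble $\alpha\in\operatorname{int}I$ and rationals $0<\rho'<\rho$, one can compute an open interval $U$ with $\alpha\in U\subset I$ and a rational $\epsilon_*>0$ with the following property. Let $\theta\in U$ have type $M$. Suppose that $g=e_1w+O(w^2)$ satisfies*
$$|g_k|\rho^k\le2R\quad(k\ge1),\qquad \|F_\theta\circ g-Tg\|_{(\rho+\rho')/2}\le\epsilon_*M^{-2}.$$
*Then $r(\theta)\ge\rho'$.*

*Proof.* Write $F=F_\theta$, $\delta=(\rho-\rho')/8$ and $s_j=\rho'+j\delta$. The hypothesis concerns the radius $s_4$. The letter $K$ denotes constants that can be computed from $\alpha,\rho,\rho'$ and the bounds on the family. They do not depend on $\theta$, $M$ or $g$.

**Step 1: a lower bound for $g'$.** On $\overline{\mathbb D}_{s_3}$, the term of degree $k$ in $g'$ has modulus at most $c_k=2R(k+1)\rho^{-k-1}s_3^k$. Choose in turn:

* an integer $\ell$ with $\sum_{k>\ell}c_k\le1/4$;
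* $U$ and $\omega>0$ such that $|\lambda^k-1|\ge\omega$ for all $\theta\in U$ and $1\le k\le\ell$;
* an integer $m$ with $\frac2{m\omega}\sum_{k=1}^\ell c_k\le1/4$.

Averaging term by term gives
$$\Big|\frac1m\sum_{j=0}^{m-1}g'(\lambda^jw)-e_1\Big|\le\frac12\qquad(|w|\le s_3).$$
Hence $|g'(\lambda^jw)|\ge1/2$ for some $j<m$.

Put $E=F\circ g-Tg$. Differentiation gives
$$DF(g)\,g'=\lambda\,Tg'+E'. \tag{5}$$
Let $L\ge2$ be a computable bound for $|DF(g)|$ on $\overline{\mathbb D}_{s_3}$, and let $\epsilon'=\|E'\|_{s_3}\le\epsilon_*/\delta$. By (5),
$$|g'(\lambda w)|+\epsilon'\le L\,(|g'(w)|+\epsilon').$$
Therefore $|g'(w)|+\epsilon'\ge L^{-m}/2$. We require $\epsilon_*\le\delta L^{-m}/4$. Then $|g'|\ge L^{-m}/4$ on $\overline{\mathbb D}_{s_3}$.

**Step 2: a holomorphic frame.** We use the standard $\bar\partial$ argument from the corona problem. Write $g'=(x,y)$ and set
$$\varphi_1=\frac{\bar x}{|x|^2+|y|^2},\qquad\varphi_2=\frac{\bar y}{|x|^2+|y|^2}.$$
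Then $x\varphi_1+y\varphi_2=1$. By Step 1, these functions and their first derivatives are bounded by $K$ on $\overline{\mathbb D}_{s_3}$. The Cauchy transform over $\mathbb D_{s_3}$ gives a function $\chi$ with
$$\bar\partial\chi=\varphi_1\bar\partial\varphi_2-\varphi_2\bar\partial\varphi_1,\qquad|\chi|\le K.$$
Since $x\bar\partial\varphi_1+y\bar\partial\varphi_2=0$, the vector function
$$v_0=(x\chi-\varphi_2,\ \varphi_1+y\chi)$$
is holomorphic on $\mathbb D_{s_3}$. It satisfies $\det(g',v_0)=1$. Cauchy's estimates give a computable $K_0\ge1$ with $\|v_0\|_{s_2}\le K_0$. Put $\kappa=1/(2K_0)$.

**Step 3: one Newton step.** Let $0<\sigma\le1$ and $\rho'\le s-2\sigma<s\le s_2$. Suppose that $\gamma=e_1w+O(w^2)$ satisfies
$$\|\gamma-g\|_s+\|\gamma'-g'\|_s\le\kappa. \tag{6}$$
Now write $E=F\circ\gamma-T\gamma$ and $\epsilon=\|E\|_s$. Note that $E=O(w^2)$.

By (6), $\|\det(\gamma',v_0)-1\|_s\le1/2$. Let $W$ be the matrix with columns $\gamma'$ and $v_0/\det(\gamma',v_0)$. Then $\det W=1$ and $\|W^{\pm1}\|_s\le K$. Put
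$$\Lambda=(TW)^{-1}DF(\gamma)\,W,$$
so that $\|\Lambda\|_s\le K$. By (5) applied to $\gamma$, the first column of $\Lambda$ is $\lambda e_1+(TW)^{-1}E'$. Since $\det\Lambda=B=\lambda\mu$, we also have
$$\lambda(\Lambda_{22}-\mu)=\Lambda_{12}\Lambda_{21}-(\Lambda_{11}-\lambda)\Lambda_{22}.$$
Consequently $\Lambda=\Lambda_0+\Lambda_1$, where
$$\Lambda_0=\begin{pmatrix}\lambda&\Lambda_{12}\\0&\mu\end{pmatrix},\qquad\|\Lambda_1\|_{s-\sigma}\le K\epsilon/\sigma.$$

Let $\eta=(TW)^{-1}E=O(w^2)$. We solve $T\xi-\Lambda_0\xi=\eta$ with $\xi=O(w^2)$, coefficient by coefficient. In components the equations are
$$T\xi_2-\mu\xi_2=\eta_2,\qquad T\xi_1-\lambda\xi_1=\eta_1+\Lambda_{12}\xi_2.$$
The divisors in the first equation have modulus at least $1-|B|$, so $\|\xi_2\|_s\le K\epsilon$. Those in the second are $\lambda^k-\lambda$ with $k\ge2$, so (3) gives $\|\xi_1\|_{s-\sigma}\le KM\epsilon/\sigma$.

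Put $u=W\xi$. The error of the corrected series is
$$F\circ(\gamma+u)-T(\gamma+u)=(TW)\Lambda_1\xi+\big[F(\gamma+u)-F(\gamma)-DF(\gamma)u\big].$$
The bracket has norm at most $K\|u\|^2$ when $\|u\|\le1$. So there is a computable $K_1$ such that
$$\|u\|_{s-2\sigma}+\|u'\|_{s-2\sigma}\le K_1M\sigma^{-2}\epsilon, \tag{7}$$
and, whenever the right side of (7) is at most $1$,
$$\|F\circ(\gamma+u)-T(\gamma+u)\|_{s-2\sigma}\le K_1M^2\sigma^{-2}\epsilon^2. \tag{8}$$

**Step 4: iteration.** Start from $\gamma_0=g$ at radius $s_2$, and use $\sigma_j=2^{-j}\min(1,\delta/2)$ at step $j$. The total loss of radius is at most $2\delta=s_2-\rho'$.

Let $\epsilon_j$ be the error at step $j$, and put $x_j=4K_1M^2\sigma_j^{-2}\epsilon_j$. We require $4K_1\sigma_0^{-2}\epsilon_*\le\kappa/2$, so that $x_0\le\kappa/2\le1/4$. By induction, the bound (7) for the $j$-th correction is at most $x_j$, and (8) gives $x_{j+1}\le x_j^2$. The corrections sum to at most $2x_0\le\kappa$, so (6) persists.

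The $\gamma_j$ converge in $\|\cdot\|_{\rho'}$ to a solution $e_1w+O(w^2)$ of $F\circ\gamma=T\gamma$. By uniqueness, this solution is $h_\theta$. ∎

**Corollary 4.** *Let $\alpha\in\operatorname{int}I$ be noble. Then $r(\alpha)>0$. Given also rationals $0<\rho'<\rho$, one can compute an open interval $U\ni\alpha$ and an integer $C$ such that, for $\theta\in U$ of type $M$, each of the following conditions implies $r(\theta)\ge\rho'$:*

*(a) $|h_k(\theta)|\rho^k\le2R$ for all $k\le N:=C(1+\lceil\log_2M\rceil)$.*

*(b) Some irrational $\tilde\theta\in I$ satisfies $r(\tilde\theta)\ge\rho$ and $|\theta-\tilde\theta|\le1/(CM^2)$.*

*Proof.* (a) Let $g$ be the truncation of $h_\theta$ to degree $N$. Its error $E$ is $O(w^{N+1})$, and $\|E\|_{s_6}\le K$. Hence $\|E\|_{s_4}\le K(s_4/s_6)^N$. This is at most $\epsilon_*M^{-2}$ for a suitable $C$.

(b) Take $g=h_{\tilde\theta}$. Lemma 1(a) gives the bound on its coefficients. With $\tilde\lambda=e^{2\pi i\tilde\theta}$, its error is
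$$E(w)=(F_\theta-F_{\tilde\theta})(g(w))+g(\tilde\lambda w)-g(\lambda w).$$
By (F2) and $|\tilde\lambda^k-\lambda^k|\le2\pi k|\theta-\tilde\theta|$, we get $\|E\|_{s_4}\le K|\theta-\tilde\theta|$. So $C\geq K/\epsilon_*$ suffices.

The positivity of $r(\alpha)$ is a version of Siegel's theorem. To derive it here, note that the proof of Proposition 3 used only (F1) and bounds on the degree and coefficients. It therefore applies, with constants independent of $\varepsilon\in(0,1]$, to $\varepsilon^{-1}F_\alpha(\varepsilon z)$. Take $\rho=1$, $\rho'=1/2$ and $g=e_1w$. The error is $O(\varepsilon)$, so $r(\alpha)\ge\varepsilon/2$ for small $\varepsilon$. ∎

**The $(\rho',\rho)$-test.** Given a noble $\theta\in U$, let $M$ be its least type and let $N$ be as in Corollary 4(a). Compute each $|h_k(\theta)|\rho^k$, $k\le N$, with error less than $R/4$. Answer NO if some computed value exceeds $3R/2$, and YES otherwise. By Corollary 4(a) and Lemma 1(a),
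$$\text{YES}\ \Rightarrow\ r(\theta)\ge\rho',\qquad\qquad\text{NO}\ \Rightarrow\ r(\theta)<\rho. \tag{9}$$
By Lemma 2, the running time is polynomial in $C$ and the bit-lengths of $\rho$ and $\theta$. The polynomial depends only on the family.

## 4. Prescribing the radius in polynomial time

**Theorem 5.** *Let $(F_\theta)$ be admissible, let $\alpha\in\operatorname{int}I$ be noble, and let $0<r_*<r(\alpha)$. Every neighbourhood of $\alpha$ contains an irrational $\theta$ such that*
$$r(\theta)=r_*,\qquad\sum_kk^j|h_k(\theta)|\,r_*^k<\infty\quad\text{for all }j\ge0. \tag{10}$$
*If the family is effective and $r_*$ is right-computable, then $\theta$ can be chosen poly-time.*

*Proof.* We prove the effective statement. The other follows from the same construction, ignoring computability and the clock.

Choose a computable, strictly decreasing sequence of rationals $\rho_j\to r_*$ with $\rho_0<r(\alpha)$. Put $\alpha_0=\alpha$. Let $V_0\subset\operatorname{int}I$ be a compact rational interval in the given neighbourhood, with $\alpha$ in its interior.

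We describe one infinite computation, equipped with a clock that counts all its steps. Stage $j$ starts with a compact interval $V_j$ and a noble $\alpha_j\in\operatorname{int}V_j$ such that
$$r(\alpha_j)\ge\rho_j,\qquad\text{and}\qquad r(\alpha_j)<\rho_{j-1}\ \text{ if }j\ge1. \tag{11}$$
Each stage consists of a preparation and a search.

**Preparation.** Put $\bar\rho=(\rho_j+\rho_{j+1})/2$. Apply Corollary 4 at $\alpha_j$ to the pairs $(\bar\rho,\rho_j)$ and $(\rho_{j+1},\bar\rho)$, and take $U$ and $C$ valid for both. Compute $k_j$ with
$$2R\sum_{k>k_j}k^j(\rho_{j+2}/\rho_{j+1})^k\le2^{-j}. \tag{12}$$
Next compute a compact rational interval $V_{j+1}\subset V_j\cap U$, with $\alpha_j$ in its interior, such that every irrational $\beta\in V_{j+1}$ satisfies
$$\sum_{k\le k_j}k^j|h_k(\beta)-h_k(\alpha_j)|\,\rho_0^k\le2^{-j},\qquad\text{and}\qquad r(\beta)<\rho_{j-1}\ \text{ if }j\ge1. \tag{13}$$
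This is possible because, by (2), each $h_k$ is Lipschitz near $\alpha_j$, on a computable neighbourhood and with a computable constant. For the second condition, search for $k$ with $|h_k(\alpha_j)|\rho_{j-1}^k>R$ and keep this inequality on $V_{j+1}$. Such a $k$ exists by (11) and Lemma 1(a).

Write $\alpha_j=[a_0;a_1,a_2,\dots]$, with convergents $p_n/q_n$ and type $M_j$. Compute $n^*$ such that for all $n\ge n^*$:

* $n$ exceeds $C$, the bit-length of $\rho_j$, and the bit-length of the list for $\alpha_j$;
* every continued fraction beginning with $a_0,\dots,a_n$ lies in $\operatorname{int}V_{j+1}$;
* $q_n^2\ge4CM_j^2$.

Idle until the clock reads at least $n^*$. The preparation then ends, and **we let $n=n_j$ be the clock reading at that moment.**

**Search.** For integers $A\ge1$, put
$$\beta_A=[a_0;a_1,\dots,a_n,A,1,1,\dots].$$
Then $\beta_1=\alpha_j$, and $\beta_A$ tends to the parabolic parameter $p_n/q_n$ as $A\to\infty$. We have $\beta_A=(A'p_n+p_{n-1})/(A'q_n+q_{n-1})$ with $A'=A+(\sqrt5-1)/2$. Therefore
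$$|\beta_{A+1}-\beta_A|\le\frac1{A^2q_n^2}\le\frac1{C\,(2AM_j)^2}. \tag{14}$$

We use the $(\bar\rho,\rho_j)$-test. By (9) and (11), its answer at $\beta_1$ is YES. Run it on $\beta_A$ for $A=2,4,8,\dots$ until it answers NO. This must happen, because $r(\beta_A)\to0$ by Lemma 1(b).

We now have YES at some $2^i$ and NO at $2^{i+1}$. Bisect, always keeping YES at the left endpoint and NO at the right. No monotonicity is needed. After $i$ further tests we have $A\ge2^i$ with YES at $A$ and NO at $A+1$. Put $\alpha_{j+1}=\beta_{A+1}$, given by the list $(a_0,\dots,a_n,A+1)$.

By (9), $r(\alpha_{j+1})<\rho_j$ and $r(\beta_A)\ge\bar\rho$. The number $\alpha_{j+1}$ has type $2AM_j$. So (14) and Corollary 4(b) give $r(\alpha_{j+1})\ge\rho_{j+1}$. This establishes (11) for the next stage.

**The limit.** The lists extend one another and define an infinite continued fraction $\theta=\lim\alpha_j$. It lies in every $V_j$, so $r(\theta)\le r_*$ by (13). Since $\theta$ is irrational, $h_k(\alpha_j)\to h_k(\theta)$ for each $k$. The inequalities $|h_k(\alpha_j)|r_*^k\le R$ pass to the limit. Hence $r(\theta)=r_*$.

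Both $r(\alpha_j)$ and $r(\alpha_{j+1})$ are at least $\rho_{j+1}$. Thus Lemma 1(a), (12) and (13) give
$$\sum_kk^j|h_k(\alpha_{j+1})-h_k(\alpha_j)|\,r_*^k\le2^{1-j}.$$
Also $\sum_kk^j|h_k(\alpha_j)|r_*^k<\infty$, because $r(\alpha_j)>r_*$. Summing over the stages $j,j+1,\dots$ proves (10).

**Running time.** Consider a time $t$ during the search of any stage $j$, and put $n=n_j$. Let $2^i$ be the last value for which the doubling phase has so far obtained YES, with $i=0$ initially.

The search began at time $n$, and at most $2i+1$ tests have been started since. Each has an input of bit-length $O(n+i)$, and both $C$ and the bit-length of $\rho_j$ are at most $n$. Hence
$$t\le Q(n+i) \tag{15}$$
for a strictly increasing integer polynomial $Q$ with $Q(x)\ge x$. **This polynomial does not depend on the stage.**

To approximate $\theta$ within $2^{-m}$, simulate the computation for $t=Q(m+2)$ steps. There are two cases.

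* *It is in the preparation of stage $j$.* Then $n_j\ge t$, so the $t$-th convergent of $\alpha_j$ is also a convergent of $\theta$. By (4), it is within $2^{1-t}\le2^{-m-1}$ of $\theta$.
* *It is in the search of stage $j$.* Then $n\le t$, and $n+i\ge m+2$ by (15). The partial quotient of $\theta$ with index $n+1$ exceeds $2^i$. By (4), $p_n/q_n$ is within $2^{1-n-i}\le2^{-m-1}$ of $\theta$.

In both cases, the simulation and the computation of the convergent take time polynomial in $m$. ∎

## 5. From the radius to the Julia sets

Let $f$ be as in (1). Choose $R_0$ such that $|p(x)|\ge3|x|$ for $|x|\ge R_0$. Orbits have the form $(x_n,x_{n-1})$, with $x_{n+1}=p(x_n)-bx_{n-1}$. We need three elementary facts.

* **(H1)** *$\mathcal K^+$ is closed, and the iterates of $f$ are locally uniformly bounded on it.* If $|x_n|\ge\max(|x_{n-1}|,R_0)$, then $|x_{n+1}|\ge2|x_n|$, and the orbit escapes by induction. So $\mathcal K^+$ is the set where $|x_n|\le\max(|x_{-1}|,R_0)$ for all $n\ge0$.
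* **(H2)** *Every bounded two-sided orbit has $\sup|x_n|\le R_0$.* Otherwise $p(x_n)=x_{n+1}+bx_{n-1}$ would give $3\sup|x_n|\le2\sup|x_n|$.
* **(H3)** *$\operatorname{int}\mathcal K^+$ is forward and backward invariant.* For $b\ne0$, the map $f$ is a homeomorphism. For $b=0$, the set $\mathcal K^+$ is the product of the filled Julia set of $p$ with $\mathbb C$, and $p$ is open.

We also use two known theorems, valid for $0<|b|<1$.

* Friedland and Milnor [FM]: $\mathcal K^-$ has zero volume. In particular $\mathcal K^-=J^-$.
* Dujardin [D, Theorem 1.1]: the support of every $f$-invariant probability measure supported on $J$ is contained in $J^*$.

In this section, $F$ is an iterate $f^\nu$, written in affine coordinates in which (F1) holds with $\theta$ irrational. We assume that $h=h_\theta$ satisfies (10), with $r_*>0$. Then $h$ extends to a $C^\infty$ map on $\overline{\mathbb D}_{r_*}$. The *Siegel disk* is $h(\mathbb D_{r_*})$. Put $\Gamma=h(\partial\mathbb D_{r_*})$.

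**Lemma 6.**
*(a) $h$ is a $C^\infty$ embedding of $\overline{\mathbb D}_{r_*}$.*
*(b) $h(\mathbb D_{r_*})\subset\operatorname{int}\mathcal K^+$.*
*(c) $\Gamma\subset J^+$.*
*(d) If $b\ne0$, then $\Gamma\subset J^*$.*

*Proof.* (a) Suppose $h'(w_0)=0$, so that $w_0\neq0$. The identity $DF(h)h'=\lambda Th'$ makes $h'$ vanish at every $\lambda^jw_0$, and hence on the circle $|w|=|w_0|$. This contradicts $h'(0)=e_1$.

Suppose $h(w_0)=h(\beta w_0)$ with $w_0\ne0$ and $|\beta|\le1$. Iterating $F$ gives $h(w)=h(\beta w)$ on the circle $|w|=|w_0|$, and hence inside it. Differentiating at $0$ gives $\beta=1$.

(b) Fix $s<r_*$. By (a) and Step 2 of Proposition 3, there is a holomorphic $v$ on a neighbourhood of $\overline{\mathbb D}_s$ with $\det(h',v)=1$. Since $\det DF=\lambda\mu$, we have $DF(h)v=\tau\,Th'+\mu\,Tv$ for a holomorphic function $\tau$.

The map $\Psi(w,\zeta)=h(w)+\zeta v(w)$ is a local biholomorphism along $\zeta=0$. The inverse function theorem gives, uniformly for $|w|\le s$ and small $\zeta$,
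$$F(\Psi(w,\zeta))=\Psi(w_1,\zeta_1),\qquad w_1=\lambda w+O(\zeta),\quad\zeta_1=\mu\zeta+O(\zeta^2).$$
Start close enough to $(w_0,0)$, where $|w_0|<s$. Since $|\mu|<1$, this formula can be iterated forever: $\zeta_j$ decays geometrically and $|w_j|$ stays below $s$. So all points near $h(w_0)$ have bounded $F$-orbits, and these orbits accumulate only on $h(\overline{\mathbb D}_s)$.

(c) Clearly $\Gamma\subset\mathcal K^+$. Suppose that $\Gamma$ meets $\operatorname{int}\mathcal K^+$. Every $F$-orbit in $\Gamma$ is dense in $\Gamma$, so $\Gamma\subset\operatorname{int}\mathcal K^+$ by (H3). Then $h(\overline{\mathbb D}_{r_*})$ lies in one component $\Omega$ of $\operatorname{int}\mathcal K^+$, and $F(\Omega)\subset\Omega$. We show that $h$ extends holomorphically across its whole circle of convergence, which is impossible.

Let $\pi_1$ be the first coordinate. By (H1), a subsequence of $N^{-1}\sum_{j<N}\lambda^{-j}\pi_1\circ F^j$ converges on $\Omega$ to a holomorphic function $\psi$. It satisfies
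$$\psi\circ F=\lambda\psi,\qquad\psi(h(w))=w\quad(|w|\le r_*).$$
Again by (H1), we can choose $m_j\to\infty$ such that $\lambda^{m_j}\to1$ and $F^{m_j}$ converges on $\Omega$ to a holomorphic map $G$.

For $z$ near $0$, the proof of (b) shows that $G(z)=h(w)$ for some $|w|<r_*$. Then $w=\psi(G(z))=\lim\lambda^{m_j}\psi(z)=\psi(z)$. By the identity theorem, $G=h\circ\psi$ on the component $\Omega'$ of $\{z\in\Omega:|\psi(z)|<r_*\}$ that contains $h(\mathbb D_{r_*})$.

Let $|w_0|=r_*$. By continuity, $d\psi(h(w_0))\,h'(w_0)=1$. So there are local coordinates $(\psi,\zeta)$ that identify a neighbourhood of $h(w_0)$ with a bidisk centred at $(w_0,0)$. The part of this bidisk where $|\psi|<r_*$ is connected and meets $h(\mathbb D_{r_*})$, so it lies in $\Omega'$. In these coordinates, $w\mapsto G(w,0)$ is a holomorphic extension of $h$ to a neighbourhood of $w_0$. This is the required contradiction.

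(d) The compact $f$-invariant set $\bigcup_{j<\nu}f^j(\Gamma)$ lies in $J^+\cap\mathcal K^-=J$. Push forward normalized Lebesgue measure on $\partial\mathbb D_{r_*}$ by each $f^j\circ h$, $0\le j<\nu$, and average. This gives an $f$-invariant probability measure supported on $J$ whose support contains $\Gamma$. Dujardin's theorem gives $\Gamma\subset J^*$. ∎

**Lemma 7.** *Suppose in addition that $f$, $\theta$ and the affine change of coordinates are computable. Let $X$ be any closed set with $\Gamma\subset X\subset J^+$. From any picture of $X$ one can enumerate the rationals in $(0,r_*)$.*

*Proof.* Let $H(w)=\sum_{k\ge0}H_kw^k$ be $h$ written in the original coordinates. Its coefficients are uniformly computable, by (2). By (10), there is an integer $S\ge\sum k|H_k|r_*^k$, and we build one into the algorithm. The truncation $H^N$ of degree $N$ satisfies $|H-H^N|\le S/N$ on $\overline{\mathbb D}_{r_*}$.

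For rational $\rho>0$, we claim that
$$\rho<r_*\iff\operatorname{dist}\big(H^N([0,\rho]),X\big)>S/N\ \text{ for some }N. \tag{16}$$
If $\rho\ge r_*$, then for every $N$ the point $H^N(r_*)$ is within $S/N$ of $H(r_*)\in\Gamma\subset X$. If $\rho<r_*$, then the compact arc $H([0,\rho])$ misses $X$ by Lemma 6(b), and the inequality holds for large $N$.

Given a picture $\pi$, the open balls of centre $z$ and radius $2^{-m}$ with $\pi(z,m)=0$ have union exactly $\mathbb C^2\setminus X$. The inequality in (16) says that finitely many of these balls cover the closed $S/N$-neighbourhood of the computable arc $H^N([0,\rho])$. When this is true, it can be verified in finite time. We run these verifications in parallel over all $\rho$ and $N$. ∎

## 6. Proofs of the main theorems

**Proof of Theorem C.** Let $O$ be an open set meeting the bifurcation locus. Choose a neutral $t_0\in O$, with periodic point $z_0$ of period $\nu$ and multiplier $\lambda(t)$. The function $\lambda(t)$ is open and has isolated critical points. After moving $t_0$ slightly, we may assume $\lambda(t_0)=e^{2\pi i\theta_0}\ne1$ with $\theta_0$ real, and $\lambda'(t_0)\ne0$.

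Put $B=b^\nu$, and consider the equations
$$f_t^\nu(z)=z,\qquad\operatorname{tr}Df_t^\nu(z)=e^{2\pi i\theta}+Be^{-2\pi i\theta}.$$
Their Jacobian with respect to $(z,t)$ is invertible at $(z_0,t_0)$. Indeed, the block $Df^\nu-\mathrm{Id}$ is invertible, and its Schur complement is the derivative of the trace along the continued periodic point, namely
$$\lambda'(t_0)\big(1-B/\lambda(t_0)^2\big)\ne0.$$
So there is a real-analytic solution $(z(\theta),t(\theta))$ on a small rational interval $I$ around $\theta_0$. Every $t(\theta)$ is neutral and lies in $O$.

This solution is computable in polynomial time. Use Newton's map with the inverse Jacobian replaced by a fixed, close rational approximation. If $I$ is small, this map is a $\frac12$-contraction of a fixed ball for all $\theta\in I$. Then $O(m)$ iterations with $O(m)$ binary places give precision $2^{-m}$.

Let $D=Df^\nu_{t(\theta)}(z(\theta))$. Fix rational vectors $v_1,v_2$ such that $(D-\mu)v_1$ and $(D-\lambda)v_2$ are non-zero on $I$, shrinking $I$ if necessary. These are eigenvectors for $\lambda$ and $\mu$ respectively. Let $F_\theta$ be $f^\nu_{t(\theta)}$ in the affine coordinates with origin $z(\theta)$ and this basis. This family is effective and satisfies (F1) and (F2). It satisfies (F3) by (H2), since $R_0$ can be chosen uniformly on $I$.

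Choose a noble $\alpha\in\operatorname{int}I$ and, by Corollary 4, a rational $r_0$ with $0<r_0<r(\alpha)$. Let $\mathcal H\subset\{1,2,\dots\}$ be the halting set, and put
$$r_*=r_0\Big(1-\sum_{e\in\mathcal H}4^{-e}\Big).$$
This number is positive and right-computable. Arbitrarily accurate approximations to it decide $\mathcal H$, because the sum has only the digits $0$ and $1$ in base $4$.

Theorem 5 gives a poly-time $\theta\in I$ satisfying (10). The parameter $t(\theta)$ is then poly-time. By Lemma 6(a), its Siegel disk is bounded by a $C^\infty$ Jordan curve. When $b=0$, the argument of Lemma 6(a) also applies to the $x$-coordinate of the parametrization, so the same holds for the Siegel disk of $p_{t(\theta)}$ in $\mathbb C$.

By Lemma 6(c) and (d), Lemma 7 applies to $X=J^+$, and also to $J$ and $J^*$ when $b\ne0$. A picture of any of these sets therefore yields approximations to $r_*$ from below. Together with the computable approximations from above, this computes $r_*$ and so decides $\mathcal H$. When $b=0$, a picture of $J(p_{t(\theta)})$ gives a picture of $J^+=J(p_{t(\theta)})\times\mathbb C$. ∎

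**Proof of Theorems A and D.** Given $\lambda\ne0$, put
$$x_0=\tfrac12(\lambda+b/\lambda),\qquad c=(1+b)x_0-x_0^2.$$
Then $(x_0,x_0)$ is a fixed point of $(x^2+c-by,x)$ with multipliers $\lambda$ and $b/\lambda$. These formulas recover $c$ from a multiplier of any fixed point, so the multiplier cannot stay constant as $c$ varies. Hence every $\lambda\ne1$ on the unit circle gives a neutral parameter. The bifurcation locus is therefore non-empty, and Theorem A follows from Theorem C.

For arbitrary $b$ with $0<|b|<1$, the family $(F_\theta)$ constructed above is still admissible. The non-effective part of Theorem 5 and Lemma 6(a) give Theorem D. ∎

**Proof of Theorem B.** The family $F_\theta(x,y)=(\lambda x+x^2,0)$ on $I=[0,1]$ is admissible and effective, with $B=0$ and $R=2$. The radius of convergence of $h_\theta$ is the conformal radius of the Siegel disk of $\lambda z+z^2$.

If $\theta$ is computable and $r(\theta)>0$, then $r(\theta)$ is right-computable by Lemma 1(a). This direction is already in [BY07].

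For the converse we use two known facts. First, $r(\beta)>0$ implies that $\beta$ is a Brjuno number [Y]. Second, if $\beta=[a_0;a_1,\dots]$ is Brjuno, then the noble numbers $\beta_n=[a_0;a_1,\dots,a_n,1+a_{n+1},1,1,\dots]$ satisfy $r(\beta_n)\to r(\beta)$ [ABC19, §1.2]. So every $r_*\in(0,\sup r)$ is less than $r(\alpha)$ for some noble $\alpha\in(0,1)$. If $r_*$ is right-computable, Theorem 5 gives the required poly-time $\theta$.

The density statement is Theorem C with $b=0$ and $p_t(x)=x^2+t$. The bifurcation locus of this family is the boundary of the Mandelbrot set [Mc, Ch. 4]. ∎

## References

[ABC04] A. Avila, X. Buff, A. Chéritat, *Siegel disks with smooth boundaries*, Acta Math. 193 (2004), 1–30.

[ABC19] A. Avila, X. Buff, A. Chéritat, *Smooth Siegel disks everywhere*, arXiv:1911.10056.

[BW] S. Boyd, C. Wolf, *Computability for Axiom A polynomial skew products of $\mathbb C^2$*, preprint.

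[BY06] M. Braverman, M. Yampolsky, *Non-computable Julia sets*, J. Amer. Math. Soc. 19 (2006); arXiv:math/0406416.

[BY07] M. Braverman, M. Yampolsky, *Constructing non-computable Julia sets*, Proc. STOC 2007; arXiv:math/0604371.

[BC] X. Buff, A. Chéritat, *The Brjuno function continuously estimates the size of quadratic Siegel disks*, Ann. of Math. 164 (2006).

[CC] D. Cheraghi, A. Chéritat, *A proof of the Marmi–Moussa–Yoccoz conjecture for rotation numbers of high type*, Invent. Math. 202 (2015).

[D] R. Dujardin, *A closing lemma for polynomial automorphisms of $\mathbb C^2$*, arXiv:1709.01378.

[DL] R. Dujardin, M. Lyubich, *Stability and bifurcations for dissipative polynomial automorphisms of $\mathbb C^2$*, Invent. Math. 200 (2015); arXiv:1305.2898.

[FM] S. Friedland, J. Milnor, *Dynamical properties of plane polynomial automorphisms*, Ergodic Theory Dynam. Systems 9 (1989).

[GRY] D. Gaidashev, R. Radu, M. Yampolsky, *Renormalization and Siegel disks for complex Hénon maps*, arXiv:1604.07069.

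[LGJV] R. de la Llave, A. González, À. Jorba, J. Villanueva, *KAM theory without action-angle variables*, Nonlinearity 18 (2005).

[Mc] C. McMullen, *Complex Dynamics and Renormalization*, Ann. of Math. Studies 135, Princeton, 1994.

[RY] C. Rojas, M. Yampolsky, *Computational intractability of attractors in the real quadratic family*, arXiv:1703.04660.

[YY] M. Yampolsky, J. Yang, *The boundaries of golden-mean Siegel disks in the complex quadratic Hénon family are not smooth*, arXiv:1609.02600.

[Y] J.-C. Yoccoz, *Petits diviseurs en dimension 1*, Astérisque 231 (1995).
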